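\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}{\par\smallskip{\sc proof. }}{\ $\Box$\par\medskip}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{Torsion modules, noetherian domains and prime spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every noetherian sober topological space is the prime spectrum of a left and right noetherian algebra over any given field. In particular, there are noetherian domains with descending chains of prime ideals of arbitrary ordinal length. This gives negative answers to the long-standing questions whether noetherian rings satisfy the descending chain condition on prime ideals and whether their chains of ideals are countable. It also shows that noetherian domains need not be productively bounded. On the other hand, those of finite injective dimension are always productively bounded.
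\end{abstract}

\maketitle

\section{Introduction}

A direct product of torsion modules over an Ore domain is certainly torsion if a single nonzero element annihilates all but finitely many factors. The domain is called {\it productively bounded} if torsion products arise in no other way. Our starting point is the following question, in which, as everywhere below, a {\it noetherian} ring is understood to be noetherian on both sides.
\begin{quote}
Is every noetherian domain productively bounded?
\end{quote}
Goodearl and Zimmermann-Huisgen \cite{gz} established productive boundedness for Ore domains of countable Krull dimension, and Bergman and Galvin \cite{bg} did so for commutative noetherian domains. Eklof, Huisgen-Zimmermann and Shelah \cite{ehs} proved that the property is equivalent to {\it weak productive boundedness}, which says that no product of infinitely many faithful modules is torsion. For domains with Krull dimension they also tied it to a countability condition on intersections of ideals.

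Behind the commutative noetherian case lies Bass's theorem \cite{ba} that every chain of ideals in a commutative noetherian ring is countable, and behind that lies the finiteness of the heights of prime ideals. Jategaonkar \cite{ja} showed that both facts fail for rings which are noetherian on one side only. For noetherian rings, the corresponding questions are among the test problems of Goodearl and Warfield \cite[Appendix]{gw}:
\begin{quote}
Does every noetherian ring satisfy the descending chain condition on prime ideals? Is every chain of ideals in a noetherian ring countable?
\end{quote}

We answer all three questions in the negative by determining the prime spectra of noetherian rings. Such a spectrum is a {\it noetherian} space (the closed sets satisfy the descending chain condition), and it is {\it sober} (each irreducible closed set is the closure of a unique point). Our main result, Theorem \ref{main}, says that there is no further restriction: {\it for every noetherian sober space $\cX$ and every field $k$, there is a noetherian $k$-algebra whose prime spectrum is homeomorphic to $\cX$ and whose ideals are all intersections of completely prime ideals.} This is a noetherian counterpart of Hochster's description \cite{ho} of the spectra of commutative rings. For commutative noetherian rings the principal ideal theorem imposes strong additional constraints; see \cite{li} for recent work on that problem.

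In Section \ref{chains} we deduce that every ordinal is the length of a descending chain of primes in a noetherian domain, that a noetherian domain which is not simple may have no prime of height one, and that productive boundedness can fail. We also prove a positive result there: Bass's theorem extends to noetherian rings of finite injective dimension, so the domains among them are productively bounded.

Our algebra is the endomorphism ring of an object in a category $R$ given by generators and relations. Some generators provide finite type projective resolutions, on both sides, for the factors by the intended ideals. The others provide one-sided inverses for certain matrices. To each point of $\cX$ we attach a factor category of $R$, which we realize as the cohomology of a differential graded category with hereditary degree zero part (Section \ref{cells}). A rank function on the hereditary part (Section \ref{her}) makes ascending chains stabilize up to a first cohomology module. That module lives on a smaller closed set, so noetherian induction applies (Sections \ref{conn} and \ref{spec}).

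The idea of making a hereditary ring noetherian by solving matrix equations generically is due to Cohn and Schofield \cite{cs}. Section \ref{her} adapts methods of Bergman, Cohn and Schofield \cite{be,co,sc} to categories, with proofs included. The differential graded categories we use are close relatives of Roiter's bocses \cite{ro}, and twisted complexes come from Bondal and Kapranov \cite{bk}.

Throughout, $k$ is a field. Categories are small and $k$-linear, and are treated as rings with several objects \cite{mi}; the product $fg$ means $f\circ g$. Right and left modules over a category $C$ are contravariant and covariant linear functors to vector spaces. We write $\add C$ for the category of formal finite direct sums of objects of $C$, and call its morphisms {\it matrices}. The finitely generated free modules are thus the $C(-,V)$ and the $C(V,-)$ with $V\in\add C$. We abbreviate `finitely generated', `finitely presented' and `differential graded' to `f.g.', `f.p.' and `dg', and we denote cohomology by $h^i$. The {\it mirror image} of a definition or statement is obtained by passing to opposite categories.

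\section{Hereditary categories}\label{her}

Call a category $H$ {\it ranked} if it satisfies the following two conditions.
\begin{itemize}
\item[(R1)] Submodules of projective left or right modules are projective.
\item[(R2)] The group $K_0(H)$ is generated by the classes of the objects of $H$, and there is a homomorphism $\rk:K_0(H)\to\mathbb Z$ which is $1$ on each object and positive on each nonzero f.g.\ projective module.
\end{itemize}
The function $\rk$ is unique, and the duality $P\mapsto P^*$ between f.g.\ projective right and left modules shows that (R2) is symmetric. By (R1), f.g.\ submodules of f.p.\ modules are f.p., and $\rk$ extends to a function $\chi$ on f.p.\ modules which is additive on exact sequences.

A f.p.\ module is {\it positive} if $\chi>0$ on all its nonzero f.g.\ submodules, and {\it negative} if $\chi<0$ on all its nonzero f.p.\ factor modules. The zero module has both properties. Finite direct sums of positive modules are positive. Every map from a negative module to a positive or a projective module is zero. A matrix $A:V\to W$ is {\it right negative} if the cokernel of $H(-,V)\to H(-,W)$ is negative. It is {\it left negative} if the cokernel of $A^*:H(W,-)\to H(V,-)$ is negative.

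\begin{lemma}\label{rank}
Let $H$ be ranked and let $P$ be a f.g.\ projective module.

{\rm (a)} Every ascending chain of f.g.\ submodules of $P$ of bounded rank is stationary.

{\rm (b)} Every f.g.\ submodule $I\subseteq P$ lies in a f.g.\ submodule $I'\subseteq P$ such that $\rk I'\le\rk P$ and $I'/I$ is negative.

{\rm (c)} For a matrix $A:V\to W$ the following are equivalent:
\begin{itemize}
\item[(i)] $A$ is right negative;
\item[(ii)] whenever $H(-,V)\to H(-,W)$ factors through a map $g:Q\to H(-,W)$, with $Q$ f.g.\ projective and $\rk Q\le\rk W$, the map $g$ is an isomorphism;
\item[(iii)] $A^*$ is injective and has positive cokernel.
\end{itemize}

{\rm (d)} The ring $H(a,a)$ is a domain for every object $a$. Moreover, there is a linear functor from $\add H$ to a semisimple abelian category which takes the objects of $H$ to simple objects and the right negative matrices to split epimorphisms.
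\end{lemma}

\begin{pf}
(a) Let the ranks be at most $r$. The union $J$ of the chain is projective, hence a direct summand of a free module $F$. If $F_0$ is a f.g.\ free summand of $F$, then $F_0/(J\cap F_0)$ embeds in $F/J$ and is therefore projective. So $J\cap F_0$ is a f.g.\ summand of $F$. It lies in some member of the chain and is a summand of that member, whence it has rank at most $r$. If we choose $F_0$ so as to maximize this rank, then $J=J\cap F_0$.

(b) Consider the f.g.\ modules $I'$ between $I$ and $P$ which have the least possible rank. For each of them the restriction map $I'^*\to I^*$ is injective, since the kernel of a nonzero map from $I'$ to a free module is a summand of smaller rank. By (a), applied inside $I^*$, one of these modules $I'$ is minimal. Every f.g.\ $I''$ with $I\subseteq I''\subsetneq I'$ then has larger rank than $I'$, which means that $I'/I$ is negative.

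(c) Condition (i) says that every proper f.g.\ submodule of $H(-,W)$ containing the image of $A$ has rank greater than $\rk W$. This is equivalent to (ii), because such submodules are projective and a surjection between f.g.\ projectives of equal rank is bijective.

By duality, (ii) says that in any factorization $H(W,-)\to Q\to H(V,-)$ of $A^*$ with $\rk Q\le\rk W$, the first map is an isomorphism. Taking for $Q$ the f.g.\ submodules of $H(V,-)$ which contain the image of $A^*$, we obtain (iii). Conversely, (iii) forces the image of $Q$ to equal the image of $A^*$, which has rank $\rk W$. So $Q$ maps isomorphically onto that image, and (ii) follows.

(d) Call a positive right module $E$ with $\chi(E)=1$ a {\it line}. Each $H(-,a)$ is a line. A nonzero map between lines is injective, since otherwise its kernel and its image would both have $\chi\ge1$. This gives the first claim.

Let $f:E\to E'$ and $g:E\to E''$ be nonzero maps of lines, with pushout $F=(E'\oplus E'')/E$. Then $\chi(F)=1$, and $\chi\ge0$ on all f.g.\ submodules of $F$, because $E'\oplus E''$ is positive. By (a) there is a maximal f.g.\ submodule $F_0\subseteq F$ with $\chi(F_0)=0$, and $F/F_0$ is a line. The induced maps $f':E'\to F/F_0$ and $g':E''\to F/F_0$ satisfy $f'f=g'g$ and are not both zero. Hence both are nonzero.

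Thus the category of lines has no zero divisors and satisfies the Ore condition. Inverting its nonzero maps, we embed it in a category $\mathcal Q$ whose morphisms have the form $s^{-1}f$ and whose nonzero morphisms are invertible. So $\add\mathcal Q$ is semisimple abelian, and the lines are its simple objects. Let $A:V\to W$ be right negative, and let $q$ be a morphism in $\add\mathcal Q$ from $W$ to a line, with $qA=0$. Taking a common denominator, write $q=s^{-1}f$. Then $fA=0$, so $f$ induces a map from the negative cokernel of $A$ to a line. Hence $f=0$, and $A$ is an epimorphism in $\add\mathcal Q$.
\end{pf}

Next we adjoin solutions of linear equations. Given matrices $A:V\to K$ and $b:W\to K$ over any category $C$, let
$$C'=C\langle c: Ac=b\rangle$$
be obtained by adjoining the entries of a matrix $c:W\to V$ subject to $Ac=b$. Let $L$ be the cokernel of $A^*:C(K,-)\to C(V,-)$. For a left $C$-module $M$ put $\Phi M=L\otimes_k M(W)$; the functor $\Phi$ is exact. Let $M_n\subseteq C'\otimes_CM$ be the span of the expressions with at most $n$ factors which are entries of $c$, and put $M_{-1}=0$. Iterating the rule $\ell\otimes u\mapsto \ell cu$ gives natural surjections
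\begin{equation}\label{gr}
\Phi^nM\longrightarrow M_n/M_{n-1}\qquad(n\ge0).
\end{equation}

\begin{lemma}\label{pbw}
If $A^*$ is injective, then the maps {\rm(\ref{gr})} are bijective. In particular, $M$ embeds in $C'\otimes_CM$, and $C'\otimes_C-$ is exact and faithful.
\end{lemma}

\begin{pf}
Put $N_{-1}=0$ and $N_0=M$. Given $N_{n-1}\subseteq N_n$, choose a vector space complement $B_n$ to $N_{n-1}(W)$ in $N_n(W)$. Let $N_{n+1}$ be the pushout of
$$N_n\longleftarrow C(K,-)\otimes_kB_n\longrightarrow C(V,-)\otimes_kB_n,$$
where the maps send $f\otimes u$ to $fbu$ and to $fA\otimes u$. The second map is injective, so $N_n\subseteq N_{n+1}$ and $N_{n+1}/N_n=L\otimes_kB_n\cong\Phi(N_n/N_{n-1})$.

The union $N$ of the $N_n$ has $N(W)=\bigoplus B_n$. It becomes a $C'$-module if we set $cu=1_V\otimes u$ for $u\in B_n$. The resulting map $C'\otimes_CM\to N$ takes $M_n$ into $N_n$, and the composite $\Phi^nM\to M_n/M_{n-1}\to N_n/N_{n-1}$ is bijective.
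\end{pf}

Call a functor between ranked categories {\it inert} if it is faithful, reflects isomorphisms between f.g.\ projective modules, and preserves and reflects both right and left negativity of matrices.

\begin{lemma}\label{step}
Let $H$ be ranked, let $A$ be right negative, and suppose that $H'=H\langle c:Ac=b\rangle$ satisfies {\rm(R1)}. Then $H'$ is ranked and $H\to H'$ is inert.
\end{lemma}

\begin{pf}
By Lemma \ref{rank}(c), $L$ is positive and Lemma \ref{pbw} applies. So $H\to H'$ is faithful and reflects isomorphisms between f.g.\ projectives.

Let $M$ be a f.p.\ left $H$-module and let $J$ be a f.g.\ $H'$-submodule of $H'\otimes_HM$. Put $J_n=J\cap M_n$ and $\bar J_n=J_n/J_{n-1}\subseteq\Phi^nM$. Then $\Phi\bar J_{n-1}\subseteq\bar J_n$, and we set
$$G_0=J\cap M,\qquad G_n=\bar J_n/\Phi\bar J_{n-1}\subseteq\Phi(\Phi^{n-1}M/\bar J_{n-1})\quad(n\ge1).$$
For $n\ge1$, the module $G_n$ lies in a direct sum of copies of $L$. We claim that
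\begin{equation}\label{layers}
H'J_n/H'J_{n-1}\cong H'\otimes_HG_n.
\end{equation}
Filter $H'J_n$ by the number $r$ of entries of $c$ applied to $J_n$. Since these entries take $J_{n-1}$ into $J_n$, the $r$th factor is, for $r\ge1$, an image of $\Phi^r\bar J_n$. But $\Phi^r\bar J_n$ injects into $M_{n+r}/M_{n+r-1}$. So the filtration induced on $H'J_n$ by $(M_m)$ has the factors $\bar J_m$ for $m\le n$ and $\Phi^{m-n}\bar J_n$ for $m\ge n$. Consequently the factors of $H'J_n/H'J_{n-1}$ are zero for $m<n$ and $\Phi^{m-n}G_n$ for $m\ge n$. The natural map $H'\otimes_HG_n\to H'J_n/H'J_{n-1}$ is therefore bijective on all factors, which proves (\ref{layers}).

We have $J=H'J_n$ for some $n$. By (\ref{layers}) and Lemma \ref{pbw}, $G_n$ is f.g. Hence it is f.p., and so $H'J_{n-1}$ is f.g. Continuing downwards, we see that $J$ has a finite filtration with factors $H'\otimes_HG_i$, where all $G_i$ are f.p., and $G_i$ is positive for $i\ge1$.

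The functor of Lemma \ref{rank}(d) extends to $H'$, since it makes $A$ a split epimorphism. Composition length then gives a homomorphism $\rk:K_0(H')\to\mathbb Z$ which is $1$ on objects. By (R2) for $H$ we have $\chi(H'\otimes_HG)=\chi(G)$ for all f.p.\ $G$, and thus
\begin{equation}\label{sum}
\chi(J)=\sum_{i\ge0}\chi(G_i).
\end{equation}
Taking $M$ free and $J$ a direct summand, we obtain (R2) for $H'$.

If $M$ is positive, so is $H'\otimes_HM$, by (\ref{sum}). If $M$ is negative and $J$ is a proper submodule, then $G_0\ne M$ and $\chi(J)\ge\chi(G_0)>\chi(M)$; so $H'\otimes_HM$ is negative. Both converses hold because $H'\otimes_H-$ is exact and faithful. This settles left negativity directly, and right negativity by Lemma \ref{rank}(c)(iii).
\end{pf}

The next observation will serve to show that our rings have no unwanted ideals.

\begin{lemma}\label{generic}
In Lemma {\rm\ref{step}}, let $K=0$ and $V=a^n$, where $a$ is an object of $H$ and $n>\rk W$. Thus the rows $c_1,\dots,c_n:W\to a$ of $c$ are adjoined freely. If $0\ne r\in H(a,a)$, then the matrix with rows $rc_1,\dots,rc_n$ is left negative over $H'$.
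\end{lemma}

\begin{pf}
Take $M=H(W,-)$ in the preceding proof, and let $J$ be a proper f.g.\ submodule of $H'(W,-)$ containing the $rc_i$. The class $u$ of $1_W$ in $(M/G_0)(W)$ is nonzero. The module $G_1\subseteq H(a^n,-)\otimes_k(M/G_0)(W)$ contains the elements $re_i\otimes u$, where the $e_i:a^n\to a$ are the projections. A linear functional sending $u$ to $1$ maps $G_1$ onto a submodule of $H(a^n,-)$ containing all $re_i$. Filtered by coordinates, this submodule has $n$ nonzero projective factors, so its rank is at least $n$. Since all $G_i$ are positive, (\ref{sum}) gives $\rk J\ge\chi(G_1)\ge n>\rk W$.
\end{pf}

\section{Cell structures}\label{cells}

A {\it cell structure} is a well-ordered set $\fS$ of {\it cells} of the kinds listed below. Each cell $t$ comes with a finite set $\sigma(t)$ of earlier cells, its {\it support}, which contains the supports of its own members. A {\it substructure} is any subset of $\fS$ which contains the supports of its members.

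We define a category $R(\fS)$ recursively by generators and relations. We start from a single object $O$ with endomorphism ring $k$. Each cell $t$ consists of data in $R(\sigma(t))$ and contributes as follows.
\begin{itemize}
\item A {\it right chain cell} is given by an object $X_0$ (the case $j=0$), or by a sequence $X_j\to\dots\to X_0$ with maps $d_j,\dots,d_1$ created by $j$ successive right chain cells. It adds an object $X_{j+1}$, an arrow $d_{j+1}:X_{j+1}\to X_j$, and the relation $d_jd_{j+1}=0$. Here $d_0=0$. We call such sequences {\it right chains}.
\item A {\it right lifting cell} is given by a right chain $X_{j+1}\to\dots\to X_0$ with $j\ge0$, and a morphism $b:W\to X_j$ with $d_jb=0$. It adds an arrow $c:W\to X_{j+1}$ and the relation $d_{j+1}c=b$.
\item A {\it right splitting cell} is given by a matrix $A:V\to W$. It adds the entries of a matrix $c:W\to V$ and the relation $Ac=1_W$.
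\end{itemize}
The three kinds of {\it left} cells are the mirror images of these. Left chains are written $Y_0\to Y_1\to\cdots$.

We study $R(\fS)$ through a dg category. In this paper a {\it twisted complex} over a dg category $(D,\partial)$ is an object $V\in\add D$ together with a matrix $\omega_V:V\to V$ of degree $1$ which is strictly triangular for some ordering of the summands and satisfies $\partial\omega_V+\omega_V^2=0$. Objects of $D$ are twisted complexes with $\omega=0$. For twisted complexes $V$ and $W$, the space $D(V,W)$ is a complex under
$$f\longmapsto\partial f+\omega_Wf-(-1)^{\deg f}f\omega_V.$$
Its cycles of degree $0$ are called {\it horizontal} maps.

We now define a dg category $D(\fS)$, together with a functor from $R(\fS)$ to the twisted complexes over $D(\fS)$ and their horizontal maps. The functor is suppressed from the notation. Again we start from the single object $O$, and again left cells are treated by symmetry.

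For a right chain put $K_1=X_0$. The cell creating $X_{j+1}$ adds to $D$ an object $K_{j+2}$ and, as free generators of degree $1$, the entries of a row $\xi:K_{j+1}\to K_{j+2}$. We put
$$\partial\xi=-\xi\omega_{K_{j+1}},\qquad X_{j+1}=K_{j+1}\oplus K_{j+2},\qquad
\omega_{X_{j+1}}=\begin{pmatrix}\omega_{K_{j+1}}&0\\ \xi&0\end{pmatrix}.$$
For $j\ge1$, the coordinate inclusion and projection
\begin{equation}\label{ses}
K_{j+1}\stackrel{\iota}{\longrightarrow}X_j\stackrel{\pi}{\longrightarrow}K_j
\end{equation}
are horizontal. We send $d_1$ to $\pi$, and $d_j$ to $\iota\pi:X_j\to K_j\to X_{j-1}$ for $j\ge2$.

For a right lifting cell, the equation $d_jb=0$ lets us regard $b$ as a horizontal map $W\to K_{j+1}$. We add to $D$ the entries of a matrix $c:W\to X_{j+1}$ of degree $0$, subject to $\pi c=b$. For a right splitting cell we add the entries of a matrix $c:W\to V$ of degree $0$, subject to $Ac=1_W$. In both cases $\partial c$ is defined by declaring $c$ horizontal. Then $\partial^2c=0$, and $\partial$ respects the new relations because both of their sides are horizontal.

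Let $H(\fS)$ be the degree $0$ part of $D(\fS)$. By forgetting the $\omega_V$, we regard matrices over $R(\fS)$ as matrices over $H(\fS)$. Each of $R(\fS)$, $D(\fS)$ and $H(\fS)$ is the direct limit of its values on the finite substructures. The formulas for $\partial$ and the triangularity of the $\omega_V$ give two further properties.
\begin{itemize}
\item[(D1)] As a graded category, $D(\fS)$ is freely generated over $H(\fS)$ by a set $\Xi$ of arrows of degree $1$. This set can be well-ordered so that each $\partial\xi$ is a $k$-linear combination of products $\xi'\xi''$ of earlier members of $\Xi$.
\item[(D2)] The generators of $D(\fS)$ can be given positive integer weights so that the differential of each generator is a linear combination of products of generators of smaller total weight.
\end{itemize}
Indeed, the generators added by any one cell can be ordered so that the differential of each involves only earlier generators, and we choose the weights recursively. By (D1), $D(\fS)$ is projective over $H(\fS)$ on either side.

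Call $\fS$ {\it sound} if, for each right (left) splitting cell $t$, the category $H(\sigma(t))$ is ranked and the matrix of $t$ is right (left) negative over it.

\begin{lemma}\label{inert}
If $\fS$ is sound, then $H(\fS)$ is ranked, and $H(\fT)\to H(\fS)$ is inert for every substructure $\fT$.
\end{lemma}

\begin{pf}
We first verify (R1) for $H=H(\fS)$. Let $\tilde H\to H$ be a full functor which is the identity on objects and whose kernel has square zero. We construct a section cell by cell. A chain cell only adds an object to $H$. A lifting cell only adds free arrows, since $\pi$ is a coordinate projection. For a right splitting cell, let $\tilde A$ be the lift of $A$ already determined and let $\tilde c$ be any lift of $c$. Then $\tilde A\tilde c$ is invertible, and we send $c$ to $\tilde c(\tilde A\tilde c)^{-1}$. Left splitting cells are similar. So all such extensions split, that is, the second Hochschild cohomology of $H$ vanishes with all coefficients. With coefficients in $\Hom_k(M,N)$ this cohomology is $\Ext^2_H(M,N)$ (see \cite{mi}), and (R1) follows.

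For finite $\fS$ we use induction on the number of cells, the empty case being trivial. Let $\fT\ne\fS$, and let $t$ be the last cell outside $\fT$. Then $\fS\setminus\{t\}$ is a substructure containing $\fT$ and $\sigma(t)$. If $t$ is a chain cell, it adds to $H(\fS\setminus\{t\})$ an isolated object with endomorphism ring $k$, which is harmless. Otherwise Lemma \ref{step} or its mirror image applies: the matrix $\pi$ of a lifting cell has zero cokernel, and the matrix of a splitting cell is negative over $H(\fS\setminus\{t\})$ by the induction hypothesis. Thus $H(\fS)$ is ranked, and $H(\fT)\to H(\fS)$ is a composite of inert functors.

In general, $H(\fS)$ and $H(\fT)$ are directed unions of categories $H(\fF)$ with $\fF$ finite. Every finite diagram of f.g.\ projective modules is defined over one of these. So (R2), faithfulness and the reflection of isomorphisms pass to the unions. By Lemma \ref{rank}(c)(ii), so does the assertion about negativity.
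\end{pf}

\begin{lemma}\label{coh}
Let $\fS$ be sound, and put $R=R(\fS)$ and $D=D(\fS)$. For all objects $Z,Z'$ of $R$, the following hold.

{\rm (a)} The cohomology of $D(Z,Z')$ is concentrated in degree $0$, and the map $R(Z,Z')\to h^0D(Z,Z')$ is bijective.

{\rm (b)} For every right chain $X_j\to\dots\to X_0$, the cohomology of $D(K_{j+1},Z)$ is concentrated in degree $0$, where it equals $R(X_j,Z)/R(X_{j-1},Z)d_j$.
\end{lemma}

\begin{pf}
Part (b) follows from (a) by induction on $j$, using the exact sequences
$$0\to D(K_j,Z)\to D(X_j,Z)\to D(K_{j+1},Z)\to0$$
which come from (\ref{ses}). By passing to direct limits, it suffices to prove (a) for finite $\fS$. So we assume (a) and (b) for $R$ and $D$, and we prove (a) for the categories $R'$ and $D'$ obtained by attaching one more cell, which we may take to be a right cell.

Suppose it is a chain cell, with new object $X=X_{j+1}=K_{j+1}\oplus K_{j+2}$. Nothing changes between old objects. For an old object $Z$ we have $D'(K_{j+2},Z)=0$, so $D'(X,Z)=D(K_{j+1},Z)$. By (b), the cohomology of this complex is $R'(X,Z)$. For any twisted complex $F$ over $D$, the complex
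$$D'(F,X)=D(F,K_{j+1})\oplus\xi D(F,K_{j+1})$$
is, up to shift, the cone of an isomorphism, and so it is acyclic. This agrees with $R'(Z,X)=0$. Taking $F=K_{j+1}$, we also see that $D'(X,X)$ has the same cohomology as $D'(K_{j+2},X)=k$. This agrees with $R'(X,X)=k$.

Suppose it is a lifting or a splitting cell. Then $R\to R'$ and $D\to D'$ are both extensions of the form considered before Lemma \ref{pbw}. Write $L_R$ and $L_D$ for the corresponding modules $L$. In the case of $D$, the map $A^*$ is injective over the degree $0$ part by Lemmas \ref{inert} and \ref{rank}(c), and hence it is injective over $D$ by (D1). The complex $L_D(Z)$ has cohomology $L_R(Z)$, concentrated in degree $0$. For a splitting cell this follows from (a). For a lifting cell it follows from (b), because then $L_D=D(K_{j+2},-)$.

By Lemma \ref{pbw}, and since $c$ is horizontal, the complex $D'(Z,Z')$ has an exhaustive ascending filtration whose factors are $D(Z,Z')$ and the tensor product complexes
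$$L_D(Z')\otimes_kL_D(W)^{\otimes(n-1)}\otimes_kD(Z,W)\qquad(n\ge1).$$
By the K\"unneth formula their cohomology is concentrated in degree $0$. So the same is true of $D'(Z,Z')$, and the factors of $h^0D'(Z,Z')$ are $R(Z,Z')$ and the spaces
$$L_R(Z')\otimes_kL_R(W)^{\otimes(n-1)}\otimes_kR(Z,W).$$
By (\ref{gr}), these same spaces map onto the factors of $R'(Z,Z')$, compatibly with the map $R'(Z,Z')\to h^0D'(Z,Z')$. Hence that map is bijective on each factor, and so it is bijective.
\end{pf}

\section{Connections}\label{conn}

In this section $\fS$ is sound, and we write $R$, $D$, $H$ for the associated categories. A {\it connection} is a right $H$-module $M$ together with a differential $\nabla$ which makes $M\otimes_HD$ a right dg $D$-module. Morphisms are the $H$-linear maps compatible with $\nabla$. Since $D$ is projective over $H$, connections form an abelian category in which kernels and cokernels are computed over $H$. Adjectives such as `f.g.' and `projective' refer to the underlying $H$-module.

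A twisted complex $V$ is a connection on $H(-,V)$, with $\nabla f=\partial f+\omega_Vf$. By triangularity it is an iterated extension of objects of $D$. For any connection $M$ we define right $R$-modules $h^i(M)$ by
$$h^i(M)(W)=h^i\Hom_D\bigl(D(-,W),\,M\otimes_HD\bigr).$$
Short exact sequences of connections give long exact sequences of these modules. The elements of $h^0(M)(W)$ are the morphisms of connections $W\to M$. For $V\in\add R$, Lemma \ref{coh} says that $h^0(V)=R(-,V)$ and that $h^i(V)=0$ for $i>0$.

\begin{lemma}\label{flag}
Let $M$ be a connection.

{\rm (a)} If $M$ is f.g., then it is a factor of a twisted complex.

{\rm (b)} Every finite subset of $M\otimes_HD^{\ge1}$ lies in a dg submodule isomorphic to the shift $D(-,F)[-1]$, for some twisted complex $F$.
\end{lemma}

\begin{pf}
Put $\Gamma=\bigoplus_{\xi\in\Xi}\xi H\subseteq D^1$. By (D1) we have $M\otimes_HD^n=M\otimes\Gamma^{\otimes n}$, where unadorned tensor products are taken over $k$ with matching objects. Let $\Gamma_n\subseteq\Gamma$ be the span of the products of generators which begin with a member of $\Xi$, have degree $1$, and have weight at most $n$. Then $\Gamma_0=0$, and $\partial\Gamma_n\subseteq\Gamma_{n-1}\otimes\Gamma$ by (D1) and (D2).

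Call a finite sequence $m_1,\dots,m_r$ of elements of $M$ a {\it flag} if $\nabla m_j\in\sum_{i<j}m_i\Gamma$ for all $j$. We show by induction on $n$ that each $m$ with $\nabla m\in M\otimes\Gamma_n$ belongs to a flag. This is clear for $n=0$. For $n>0$, write $\nabla m=\sum u_i\gamma_i$ with linearly independent $\gamma_i\in\Gamma_n$. From $\nabla^2m=0$ we get
$$\sum(\nabla u_i)\gamma_i=-\sum u_i\,\partial\gamma_i\in M\otimes\Gamma_{n-1}\otimes\Gamma,$$
and so $\nabla u_i\in M\otimes\Gamma_{n-1}$. We concatenate flags containing the $u_i$ and append $m$.

By concatenating flags, and deleting terms which are linear combinations of their predecessors, we can place any finite subset of $M$ in the span of a $k$-linearly independent flag. For such a flag write $\nabla m_j=\sum_{i<j}m_i\omega_{ij}$ with $\omega_{ij}\in\Gamma$. The entries of $\partial\omega+\omega^2$ lie in $\Gamma\otimes\Gamma$, so $\nabla^2=0$ and linear independence force $\partial\omega+\omega^2=0$. Thus $\omega$ defines a twisted complex with a morphism to $M$ whose image contains the flag. This proves (a).

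For (b), note that $M\otimes_HD^{\ge1}$ is a free $D$-module on the composable products $m\xi$, where $m$ runs through a $k$-basis of $M$ and $\xi\in\Xi$. Choose a linearly independent flag and a finite set $\Xi_0\subseteq\Xi$ such that the given elements lie in the submodule $G$ generated by the $m_j\xi$ with $\xi\in\Xi_0$. By (D1) we may enlarge $\Xi_0$, keeping it finite, so that the $\omega_{ij}$ and the $\partial\xi$ for $\xi\in\Xi_0$ involve no other members of $\Xi$. Then
$$\nabla(m_j\xi)=\sum_{i<j}m_i\omega_{ij}\xi+m_j\,\partial\xi$$
is a $D$-linear combination of basis elements of $G$ which precede $m_j\xi$ lexicographically. All these basis elements have degree $1$, so $G$ has the required form.
\end{pf}

\begin{lemma}\label{hone}
Let $\cN$ be a class of right $R$-modules which is closed under submodules, factor modules and extensions, and which contains $h^1(a)$ for every object $a$ of $D$. Then $h^1(M)\in\cN$ for every f.g.\ projective connection $M$.
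\end{lemma}

\begin{pf}
For twisted complexes this follows from the long exact sequence. In general, Lemma \ref{flag}(a) gives an exact sequence $0\to M'\to F\to M\to0$ with $F$ a twisted complex. Hence we have an exact sequence
$$h^1(F)\longrightarrow h^1(M)\stackrel{\delta}{\longrightarrow}h^2(M').$$
Choose an $H$-linear section $s:M\to F$. Then $\delta$ is induced by
$$\theta=\nabla(s\otimes1)-(s\otimes1)\nabla:\ M\otimes_HD\longrightarrow M'\otimes_HD,$$
which is $D$-linear of degree $1$ and anticommutes with $\nabla$. Since $M$ is f.g., Lemma \ref{flag}(b) shows that $\theta$ factors through $D(-,F')[-1]$ for some twisted complex $F'$. So $\delta$ factors through $h^1(F')$. Thus both the kernel and the image of $\delta$ belong to $\cN$.
\end{pf}

\section{Noetherian rings with prescribed spectrum}\label{spec}

Fix a nonempty noetherian sober space $\cX$. For $x\in\cX$, let $U_x$ be the complement of $\overline{\{x\}}$. This is the largest open set not containing $x$. Every open set is a finite intersection of sets $U_x$.

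A cell structure $\fS$ is {\it labelled} if every object $V$ of $R(\fS)$ carries an open set $|V|$, and every chain carries an open set $U$, subject to the following rules and their mirror images:
\begin{itemize}
\item $|O|=\cX$;
\item in a right chain carrying $U$, we have $|X_j|=U\cap|X_0|$ for all $j\ge1$;
\item a lifting cell for this chain with $j=0$ has $|W|\subseteq U$.
\end{itemize}

Given $x\in\cX$, call an object $V$ {\it absent} if $x\notin|V|$. We form a cell structure $\fS_x$ such that $R(\fS_x)$ is the factor of $R(\fS)$ by the identities of the absent objects. To do so, delete each chain or lifting cell whose new arrow has an absent source or target. Replace the data of each remaining cell $t$ by their images in $R(\sigma(t)_x)$, dropping absent objects from all matrices.

The description of $R(\fS_x)$ follows by induction on the cells, since the relation of a deleted cell also has an absent source or target. For a lifting cell with $j=0$ this uses the third rule: if $X_1$ is absent, then so is $W$ or $X_0$. Note that $\fS_x$ depends only on which objects are absent. When all $\fS_x$ are sound, we call a matrix over $R(\fS)$ {\it right (left) admissible} if it is right (left) negative over $H(\fS_x)$ for every $x$.

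We now build labelled structures $\emptyset=\fS^0\subseteq\fS^1\subseteq\cdots$. To pass from $\fS^n$ to $\fS^{n+1}$, we attach the following cells:
\begin{itemize}
\item for every object $V$ of $R(\fS^n)$ not treated in an earlier round, and every open set $U$, an infinite right chain $X^U(V)$ and an infinite left chain $Y^U(V)$, both carrying $U$, with $X_0^U(V)=Y_0^U(V)=V$;
\item a lifting cell for every choice of data in $R(\fS^n)$ which the rules permit;
\item a new right (left) splitting cell for every right (left) admissible matrix over $R(\fS^n)$.
\end{itemize}
Each new cell is given a finite support over which its data are defined; for lifting and splitting cells we take it inside $\fS^n$. By Lemma \ref{inert} and induction, all $\fS^n_x$ are sound.

From now on $\fS=\bigcup\fS^n$ and $R=R(\fS)$. Each $\fS_x$ is sound, and we write $R_x$, $D_x$, $H_x$ for its categories. For an open set $U$, let $P_U$ be the ideal of $R$ generated by the identities of the objects $W$ with $|W|\subseteq U$. Thus $R_x=R/P_{U_x}$. We extend $X^U$ and $Y^U$ additively to $\add R$. The construction and Lemma \ref{inert} give the following properties, together with their mirror images.
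\begin{itemize}
\item[(P1)] $R(-,X^U(V))$ is a projective resolution of $(R/P_U)(-,V)$.
\item[(P2)] Every right admissible matrix over $R$ has a right inverse.
\item[(P3)] If $x\in U$, then $X^U(V)$ is a split exact complex over $H_x$. If $x\notin U$, then its terms of positive degree vanish over $H_x$.
\end{itemize}

\begin{lemma}\label{lattice}
Let $U$ and $U'$ be open sets.

{\rm (a)} $P_{U\cup U'}=P_U+P_{U'}$.

{\rm (b)} The complex $(R/P_{U'})(-,X^U(V))$ has no homology in positive degrees.

{\rm (c)} $P_{U\cap U'}=P_U\cap P_{U'}$.
\end{lemma}

\begin{pf}
(a) If $|W|\subseteq U\cup U'$, then $(d_1,d_1):X_1^U(W)\oplus X_1^{U'}(W)\to W$ is surjective over every $H_x$. By (P2) it has a right inverse, so $1_W\in P_U+P_{U'}$.

(b) Call the complex $C^U$. By (P1), the homology of $C^U(W)$ is
$$\Tor^R_*\bigl((R/P_U)(-,V),\ (R/P_{U'})(W,-)\bigr).$$
By the mirror image of (P1), this is also the homology of $(R/P_U)(Y^{U'}(W),V)$. The latter complex vanishes if $|W|\subseteq U$, and it vanishes in positive degrees if $U'\subseteq U$.

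In particular, $C^{U\cup U'}$ has no homology in positive degrees, and $C^{U\cup U'}(W)$ is exact whenever $|W|\subseteq U\cup U'$. The homology of $C^U$ is annihilated by $P_U$ and by $P_{U'}$. So, by (a), $C^U(W)$ is also exact for these $W$. Now $C^U$ and $C^{U\cup U'}$ agree in degree $0$, and all their other terms are represented by such objects $W$. The usual comparison argument for resolutions shows that they are homotopy equivalent.

(c) Let $r:W\to V$ lie in $P_U\cap P_{U'}$. By (P1), $r=d_1u$ for some $u:W\to X_1^U(V)$. By (b), $u=d_2v+u'$ with $u'\in P_{U'}$. Then $r=d_1u'$, and $u'$ factors through $X_1^{U'}(X_1^U(V))$, whose label is contained in $U\cap U'$. The reverse inclusion is clear.
\end{pf}

Admissibility is a condition at all points of $\cX$ at once. The next lemma allows us to work at a single point.

\begin{lemma}\label{kill}
If a matrix $A:V\to W$ over $R$ is right negative over $H_x$, then it is surjective over $H_x$.
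\end{lemma}

\begin{pf}
Let $A$ be defined over the finite substructure $\fF$. Let $U$ be the intersection of those labels of objects of $R(\fF)$ which contain $x$. For $y\in U\cap\overline{\{x\}}$ we have $\fF_y=\fF_x$. Two applications of Lemma \ref{inert} show that $A$ is right negative over $H_y$ for these $y$.

Put $W'=X_1^U(W)$. By (P1), choose $\tilde A:X_1^U(V)\to W'$ with $d_1\tilde A=Ad_1$, and consider
$$A'=(\tilde A,\,d_2,\,d_1):\ X_1^U(V)\oplus X_2^U(W)\oplus X_1^{U_x}(W')\longrightarrow W'.$$
We compute the cokernel of $A'$ over each $H_y$ by means of (P3). If $y\notin U$, then $W'$ vanishes. If $y\in U_x$, then the third component is surjective. In the remaining case, $y\in U\cap\overline{\{x\}}$, the third component vanishes, the cokernel of the second is $W$, and $X_1^U(V)\to V$ is surjective. So in this case $A'$ and $A$ have isomorphic cokernels.

Thus $A'$ is right admissible, and by (P2) it has a right inverse. Taking $y=x$, we conclude that the cokernel of $A$ over $H_x$ is zero.
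\end{pf}

\begin{lemma}\label{noeth}
For every open set $U$, all f.g.\ left and right modules over $R/P_U$ are noetherian.
\end{lemma}

\begin{pf}
By symmetry it suffices to treat right modules. By noetherian induction we may assume the claim for all open sets properly containing $U$. The case $U=\cX$ is trivial. If $U$ is the intersection of two larger open sets, the claim follows from Lemma \ref{lattice}(c). So let $U=U_x$. We work with connections for the sound structure $\fS_x$.

{\it Step 1.} Let $\cN$ be the class of noetherian right $R_x$-modules which are annihilated by $P_{U'}$ for some open neighborhood $U'$ of $x$. Being annihilated by $P_{U'}$ means vanishing on the objects with label inside $U'$. So $\cN$ is closed under submodules, factor modules and extensions. We check that $h^1(a)\in\cN$ for every object $a$ of $D_x$.

If $a=O$, or if $a$ comes from a left chain, then $h^1(a)=0$ by Lemma \ref{coh} and its mirror image. Otherwise $a=K_{j+1}$, with $j\ge1$, comes from a chain $X^{U'}(V)$ with $x\in U'$. By (\ref{ses}), $h^1(K_{j+1})$ is the cokernel of $R_x(-,X_j)\to h^0(K_j)$, and $h^0(K_j)$ is the kernel of $d_{j-1}$ on $R_x(-,X_{j-1})$. So $h^1(K_{j+1})$ is the homology of $R_x(-,X^{U'}(V))$ in degree $j-1$. By Lemma \ref{lattice}, this is zero for $j\ge2$ and equals $(R/P_{U\cup U'})(-,V)$ for $j=1$. The last module lies in $\cN$ by the induction hypothesis.

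Lemma \ref{hone} now gives $h^1(M)\in\cN$ for every f.g.\ projective connection $M$.

{\it Step 2. Every f.g.\ connection is a factor of an object of $\add R_x$.} By Lemma \ref{flag}(a) it suffices to treat a twisted complex $F\ne0$, and we use induction on its rank. There is an exact sequence $0\to F'\to F\to a\to0$, where $F'$ is a twisted complex and $a$ is an object of $D_x$. Since all our chains are infinite, (\ref{ses}) and its mirror image provide a surjection $p:W\to a$ with $W$ an object of $R_x$.

The obstruction to lifting $p$ to $F$ lies in $h^1(F')(W)$. By Step 1, it is annihilated by $d_1:X_1^{U'}(W)\to W$ for some open $U'$ containing $x$. So $pd_1$ lifts to $F$, and $pd_1$ is still surjective by (P3). Together with a surjection onto $F'$, this lift gives a surjection onto $F$.

{\it Step 3. If $W\in\add R_x$ and $I\subseteq W$ is a f.g.\ subconnection, then $\rk I\le\rk W$.} Choose an $H_x$-submodule $I'$ of $W$ as in Lemma \ref{rank}(b). By the Leibniz rule, $\nabla$ induces an $H_x$-linear map
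$$I'/I\longrightarrow (W/I')\otimes_{H_x}D_x^1.$$
The source is negative and the target is free, by (D1). So the map is zero, and $I'$ is a subconnection. Applying Step 2 twice, and then Lemma \ref{coh}(a), we see that $I'/I$ is the cokernel over $H_x$ of a matrix over $R_x$. By Lemma \ref{kill}, $I'=I$.

{\it Step 4.} Let $J_1\subseteq J_2\subseteq\cdots$ be f.g.\ submodules of $R_x(-,W)$. Write $J_n$ as the image of a matrix $A_n:V_n\to W$, and let $I_n$ be the image of $A_n$ as a morphism of connections. The $I_n$ form an ascending chain. By Step 3 and Lemma \ref{rank}(a), there is an $m$ such that $I_n=I_m$ for all $n\ge m$. Hence all $J_n$ lie in $h^0(I_m)$.

The kernel $M$ of $V_m\to I_m$ is a f.g.\ projective connection, and the long exact sequence embeds $h^0(I_m)/J_m$ in $h^1(M)$. This module is noetherian by Step 1. So the chain $(J_n)$ is stationary.
\end{pf}

\begin{theorem}\label{main}
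Let $\cX$ be a nonempty noetherian sober space and let $k$ be a field. There is a left and right noetherian $k$-algebra $\Lambda$, of cardinality at most $\max(\aleph_0,|k|,|\cX|)$, with the following properties:

{\rm (1)} the lattice of ideals of $\Lambda$ is isomorphic to the lattice of open subsets of $\cX$;

{\rm (2)} every proper ideal of $\Lambda$ is a finite intersection of completely prime ideals;

{\rm (3)} $\Spec\Lambda$ is homeomorphic to $\cX$.

\noindent Consequently, a topological space is the prime spectrum of a noetherian ring if and only if it is noetherian and sober.
\end{theorem}

\begin{pf}
Put $\Lambda=(R/P_\emptyset)(O,O)$, and let $\fa_U$ be the image of $P_U(O,O)$ in $\Lambda$. The bound on the cardinality is clear from the construction, since each open set is determined by finitely many points. A one-sided ideal of $\Lambda$ is recovered by evaluating at $O$ the $R/P_\emptyset$-module which it generates. So $\Lambda$ is noetherian by Lemma \ref{noeth}.

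By Lemma \ref{lattice}, the map $U\mapsto\fa_U$ takes finite unions to sums and preserves finite intersections. By Lemma \ref{coh}, the ring $\Lambda/\fa_{U_x}=R_x(O,O)$ is a subring of $H_x(O,O)$, so it is a domain by Lemma \ref{rank}(d).

We shall use the following source of free arrows. For $V,W\in\add R$, the projection $W\oplus V\to W$ is right admissible, so it receives a new splitting cell in every sufficiently late round. Such a cell supplies a matrix $z:W\to V$. Its effect on each hereditary category is to adjoin the entries of $z$ freely.

{\it The map $U\mapsto\fa_U$ is injective.} Take such a matrix $z:Y_1^U(O)\to X_1^U(O)$. The composite
$$O\longrightarrow Y_1^U(O)\stackrel{z}{\longrightarrow}X_1^U(O)\longrightarrow O$$
lies in $P_U$. For $x\in U$, its image in $H_x$ is one of the freely adjoined entries of $z$, which is nonzero by Lemma \ref{inert}. So $U=\{x:\fa_U\not\subseteq\fa_{U_x}\}$.

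{\it The map $U\mapsto\fa_U$ is surjective.} Let $r\in R(O,O)$ be defined over the finite substructure $\fF$, and put $U=\{x: r\ne0\text{ in }R_x\}$. We first check that $U$ is open. Let $x\in U$, and let $y$ lie in all those labels of objects of $R(\fF)$ which contain $x$. Then $R(\fF_x)$ is a factor of $R(\fF_y)$, so $r\ne0$ in $R(\fF_y)$. By Lemmas \ref{inert} and \ref{coh}, the functor $R(\fF_y)\to R_y$ is faithful, and so $y\in U$. Writing the open set $U$ as a finite intersection of sets $U_x$, we obtain $r\in P_U$ from Lemma \ref{lattice}(c).

Now put $W=Y_1^U(O)$. Over $H_x$, this object has rank $2$ if $x\in U$ and is zero otherwise. Take a splitting cell $t\notin\fF$ which supplies a matrix $W\to O^3$, with rows $z_1,z_2,z_3$. For $x\in U$, apply Lemma \ref{generic} to the attachment of $t$ to $(\fF\cup\sigma(t))_x$, and then apply Lemma \ref{inert}. It follows that the matrix with rows $rz_1,rz_2,rz_3$ is left admissible, so it has a left inverse over $R$. Every element of $P_U(O,O)$ factors through $W$, by the mirror image of (P1), and hence lies in the ideal of $R(O,O)$ generated by $r$. So the image of $r$ in $\Lambda$ generates $\fa_U$. Since every ideal of $\Lambda$ is a finite sum of principal ideals, this proves (1).

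Every proper ideal is thus a finite intersection of the completely prime ideals $\fa_{U_x}$. This proves (2), and it shows that the $\fa_{U_x}$ are the only prime ideals. They are distinct, and $\fa_{U_x}\supseteq\fa_U$ if and only if $x\notin U$. So $x\mapsto\fa_{U_x}$ is a homeomorphism, which is (3). The final assertion follows, the empty space being the spectrum of the zero ring.
\end{pf}

\section{Chains of ideals and torsion products}\label{chains}

We return to the questions of the introduction.

\begin{corollary}\label{ord}
For every ordinal $\kappa$ and every field $k$, there is a noetherian $k$-algebra which is a domain and whose proper ideals form a strictly descending chain $(Q_\alpha)_{\alpha\le\kappa}$ of completely prime ideals.

In particular, a noetherian domain need not satisfy the descending chain condition on prime ideals, and it may contain chains of prime ideals of any cardinality.
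\end{corollary}

\begin{pf}
Apply Theorem \ref{main} to the set of ordinals $\le\kappa$, with the intervals $[0,\alpha]$ as the nonempty closed sets. The least ideal $Q_\kappa=0$ is completely prime.
\end{pf}

For $\kappa=\omega$ and countable $k$, we obtain a countable noetherian domain whose ideals are exactly $\Lambda\supsetneq Q_0\supsetneq Q_1\supsetneq\dots\supsetneq0$. All its nonzero primes have infinite height, so it has no prime of height one.

\begin{corollary}\label{npb}
For every infinite cardinal $\mu$, there is a noetherian domain which has, on either side, a faithful module $M$ such that the direct power $M^\mu$ is torsion. Such a domain is not weakly productively bounded, and hence not productively bounded, on either side.
\end{corollary}

\begin{pf}
Take $\kappa=\mu^+$ in Corollary \ref{ord}, and put $M=\bigoplus_{\alpha<\kappa}\Lambda/Q_\alpha$. The annihilator of $M$ is an ideal contained in every $Q_\alpha$ with $\alpha<\kappa$, so it is zero. Since $\kappa$ is regular, any $\mu$ elements of $M$ are annihilated by a single $Q_\alpha$ with $\alpha<\kappa$.
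\end{pf}

Our last result shows that such examples must have infinite injective dimension, and in particular infinite global dimension.

\begin{theorem}\label{inj}
Let $\Lambda$ be a noetherian ring which has finite injective dimension as a left module over itself. Then every chain of submodules of a f.g.\ right $\Lambda$-module is countable. If $\Lambda$ is a domain, then it is right productively bounded.
\end{theorem}

\begin{pf}
An uncountable chain in a noetherian module contains a strictly descending chain $(M_\alpha)_{\alpha<\omega_1}$; suppose we have one. Call an inverse system of abelian groups {\it stable} if it is isomorphic, as a pro-object, to a constant system. In the abelian category of pro-objects, stable systems are closed under kernels, cokernels and extensions; see \cite[\S8.6]{ks} for the dual statement.

Fix $i\ge0$, and let $N$ be the direct limit of the noetherian left modules $N_\alpha=\Ext^i_\Lambda(M_\alpha,\Lambda)$. Every countable subset of $N$ lies in the image of some $N_\alpha$, so $N$ is noetherian. Hence $N_\alpha\to N$ is surjective for large $\alpha$. Its kernel is f.g., and therefore maps to zero in some later $N_\beta$. Thus $(N_\alpha)$ is isomorphic to $N$ as an ind-object. For every injective left module $E$, the natural isomorphisms
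$$\Tor_i^\Lambda(M_\alpha,E)\cong\Hom_\Lambda(\Ext^i_\Lambda(M_\alpha,\Lambda),E)$$
now show that the systems $(\Tor_i^\Lambda(M_\alpha,E))_\alpha$ are stable.

By the long exact sequence and induction, the same holds for every left module $E$ of finite injective dimension. Taking $E=\Lambda$ and $i=0$, we find that $(M_\alpha)$ is stable. So the system of the $M_\alpha/\bigcap_\beta M_\beta$ is zero as a pro-object. Its transition maps are injective, so its terms are eventually zero. This contradicts the choice of the chain.

Finally, let $\Lambda$ be a domain. Every family of right ideals with zero intersection has a countable subfamily with zero intersection, since otherwise the countable intersections would contain a strictly descending chain of length $\omega_1$. For a right Ore domain with Krull dimension, and in particular for a noetherian domain, this condition implies right productive boundedness. This is the implication (5) $\Rightarrow$ (2) of \cite[Theorem 8]{ehs}, in the noncommutative form described in the introduction of that paper; see also \cite{bg}.
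\end{pf}

\begin{thebibliography}{99}

\bibitem{ba} H. Bass, {\it Descending chains and the Krull ordinal of commutative Noetherian rings}, J. Pure Appl. Algebra {\bf 1} (1971), 347--360.

\bibitem{be} G. M. Bergman, {\it Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. {\bf 200} (1974), 33--88.

\bibitem{bg} G. M. Bergman and F. Galvin, {\it Transversals of families in complete lattices, and torsion in product modules}, Order {\bf 3} (1987), 391--403.

\bibitem{bk} A. I. Bondal and M. M. Kapranov, {\it Enhanced triangulated categories}, Math. USSR-Sb. {\bf 70} (1991), 93--107.

\bibitem{co} P. M. Cohn, {\it Free Ideal Rings and Localization in General Rings}, Cambridge Univ. Press, 2006.

\bibitem{cs} P. M. Cohn and A. H. Schofield, {\it Two examples of principal ideal domains}, Bull. London Math. Soc. {\bf 17} (1985), 25--28.

\bibitem{ehs} P. C. Eklof, B. Huisgen-Zimmermann and S. Shelah, {\it Torsion modules, lattices and p-points}, Bull. London Math. Soc. {\bf 29} (1997), 547--555; arXiv:math/9703221.

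\bibitem{gw} K. R. Goodearl and R. B. Warfield, Jr., {\it An Introduction to Noncommutative Noetherian Rings}, 2nd ed., Cambridge Univ. Press, 2004.

\bibitem{gz} K. R. Goodearl and B. Zimmermann-Huisgen, {\it Boundedness of direct products of torsion modules}, J. Pure Appl. Algebra {\bf 39} (1986), 251--273.

\bibitem{ho} M. Hochster, {\it Prime ideal structure in commutative rings}, Trans. Amer. Math. Soc. {\bf 142} (1969), 43--60.

\bibitem{ja} A. V. Jategaonkar, {\it A counter-example in ring theory and homological algebra}, J. Algebra {\bf 12} (1969), 418--440.

\bibitem{ks} M. Kashiwara and P. Schapira, {\it Categories and Sheaves}, Springer, 2006.

\bibitem{li} X. Li, {\it Which posets are spectra of Noetherian rings? The case of height at most one}, arXiv:2610.33675.

\bibitem{mi} B. Mitchell, {\it Rings with several objects}, Adv. Math. {\bf 8} (1972), 1--161.

\bibitem{ro} A. V. Roiter, {\it Matrix problems and representations of BOCS's}, in: Representation Theory I, Lecture Notes in Math. {\bf 831}, Springer, 1980, 288--324.

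\bibitem{sc} A. H. Schofield, {\it Representations of Rings over Skew Fields}, London Math. Soc. Lecture Note Ser. {\bf 92}, Cambridge Univ. Press, 1985.

\end{thebibliography}

\end{document}
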